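\documentclass{amsart}

\usepackage{amssymb}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newtheorem*{maintheo}{Main result}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\newtheorem*{theoD}{Theorem D}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\X}{\mathrm{X}}
\newcommand{\Y}{\mathrm{Y}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\ten}{\otimes}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\dem}{\noindent {\bf Proof. }}
\newcommand{\demof}[1]{\noindent {\bf Proof of #1. }}
\newcommand{\fin}{\hspace*{\fill} $\square$ \vskip0.2cm}

\begin{document}

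\title[A converse to the embedding of $L_q$ into $L_p$]
{A converse to the operator space \\ embedding of $L_q$ into $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section*{Introduction}

For exponents between $1$ and $2$, the class of subspaces of $L_q$
grows as $q$ decreases. This was discovered for function spaces by
Bretagnolle, Dacunha-Castelle and Krivine \cite{BDK}. After Junge's
work on the Banach space problem \cite{J0} and on the operator
Hilbert space $\mathrm{OH}$ \cite{J2}, and Xu's work on row and
column spaces \cite{X}, Junge and Parcet \cite{JP,JPm} obtained the
general noncommutative statement. If $1 \le p < q \le 2$, every space
$L_q(\M)$ embeds completely isomorphically into some $L_p(\A)$, and
$\A$ may be chosen $\mathrm{QWEP}$ or hyperfinite when $\M$ is so.
Thus the subspaces of all these spaces are found together inside
preduals of von Neumann algebras. Here we show that the exponent can
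be recovered exactly from there.

\begin{maintheo}
Let $1 \le p < q \le 2$ and let $\X$ be an operator space. The
following are equivalent.
\begin{itemize}
\item[i)] $\X$ embeds completely isomorphically into some $L_q(\M)$.
\item[ii)] $\ell_q(\X)$ embeds completely isomorphically into some
$L_p(\A)$.
\end{itemize}
The best distortions in {\rm i)} and {\rm ii)} agree up to constants
depending only on $p$ and $q$. In addition,
\begin{itemize}
\item[\textbf{(a)}] The same holds if $\M$ and $\A$ are both required
to be $\mathrm{QWEP}$.
\item[\textbf{(b)}] Both statements hold for Banach spaces and
isomorphic embeddings.
\end{itemize}
\end{maintheo}

The implication i) $\Rightarrow$ ii) is a reformulation of the
Junge/Parcet theorem, and our contribution is its converse. The
commutative model is due to Kalton \cite{Ka}: for $1 \le q < 2$, a
Banach space $\X$ embeds into $L_q$ if and only if $\ell_q(\X)$
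embeds into $L_0$. The noncommutative statement is not a formal
consequence of this one even for sequence spaces, since there are
symmetric sequence spaces which embed into a noncommutative $L_p$
space and not into $L_p(0,1)$, see Gao and Huang \cite{GH}.

The closest noncommutative results are the forms of Rosenthal's
theorem \cite{Ro} and of Maurey's factorization theorem obtained by
Pisier \cite{P0} and by Junge and Parcet \cite{JPr,JPf}. They
factorize a given map with values in $L_p$ through $L_r$ for some
$r>p$, and they involve a strict loss in the exponent. In the
situation of ii), that approach is limited to $r<q$. The loss is
inherent in factorization, because $q$-stable variables are not
$q$-integrable. At the endpoint the embedding has to be produced in
another way.

The case $q=2$ deserves a separate statement. There is a large supply
of Hilbertian operator spaces in noncommutative $L_1$, including all
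quotients of subspaces of $R \oplus C$, see \cite{J2}. Only one
structure survives the formation of $\ell_2$-sums.

\begin{theoA}
Let $1 \le p < 2$ and let $\X$ be an operator space. Then
$\ell_2(\X)$ embeds completely isomorphically into a noncommutative
$L_p$ space if and only if $\X$ is completely isomorphic to
$\mathrm{OH}(I)$ for some set $I$. If $\X$ is a Banach space,
$\ell_2(\X)$ embeds isomorphically into a noncommutative $L_p$ space
if and only if $\X$ is isomorphic to a Hilbert space.
\end{theoA}

Let us describe the argument. Given two matrices $x,y$ with entries
in $\X$, write $x \prec y$ when every linear map from $\X$ into an
$L_q$ space gives $x$ a norm no larger than that of $y$. By the
Hahn-Banach theorem, it is enough to show that $x \prec y$ implies
$\|x\| \lesssim \|y\|$ in $S_q(\X)$. To test an embedding $T:
\ell_q(\X) \to L_p(\A)$, we place tensor independent copies of $x$ in
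different coordinates of $\ell_q(\X)$ and multiply them by scalars
with a $q$-stable tail. Before applying $T$, a law of large numbers
shows that the $p$-norm of this sum detects the $q$-norm of $x$.
After applying $T$, the noncommutative Rosenthal inequality expresses
it by a three term $\K$-functional. The point is that this functional
can be computed using $L_q$ norms of linear images alone, so that it
is monotone for $\prec$.

To be precise, let $(\NN,\tau)$ be a von Neumann algebra with a
normal faithful tracial state and let $\PP$ be a finite dimensional
algebra with a faithful tracial state. Set $1/s = 1/p - 1/2$. For a
measurable function $z: \R_+ \to L_p(\PP \ten \NN)$ we define
\begin{equation} \label{defK}
\K(z) = \inf_{z(t) = a(t) + r b(t) + c(t) r'} \Big\{ \|a\|_p +
\|r\|_s \|b\|_2 + \|c\|_2 \|r'\|_s \Big\}.
\end{equation}
Here $r,r' \in L_s(\NN)$, while the norms of $a,b,c$ are taken over
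$L_\infty(\R_+) \bar\ten \PP \bar\ten \NN$. A \emph{dyadic density}
is a sequence $e = (e_j)_{j \ge 0}$ of orthogonal projections in
$\NN$ with $\sum_j e_j = 1$ and $\sum_j 2^j \tau(e_j) \le 2$. We
associate to it the maps
$$h_j(z) = f_j z f_j - f_{j-1} z f_{j-1}, \quad \mbox{where} \quad
f_j = e_0 + \cdots + e_j, \quad f_{-1}=0.$$

\begin{theoB}
If $1 \le p < q < 2$ and $Z \in \PP \ten \NN$, then
$$\K \big( t^{-\frac1q} \ten Z \big) \sim \inf_e \Big( \sum_{j \ge 0}
2^{j(1-\frac qp)} \|h_j(Z)\|_{L_q(\PP \ten \NN)}^q \Big)^{\frac1q},$$
where $e$ runs over the dyadic densities of $\NN$. The constants
depend only on $p,q$.
\end{theoB}

Functionals of this kind appear in \cite{P0}, and the idea of
splitting an operator into triangular parts along the spectrum of a
density is taken from \cite{JPr}. Treating the pieces $h_j(Z)$
separately is what gives a two-sided formula with no loss of
exponent, also for $p=1$.

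Our first application determines how far the Junge/Parcet theorem can
be iterated.

\begin{theoC}
Let $1 \le p \le 2$ and $1 \le q_1, \ldots, q_r < \infty$. Let $\Y =
\mathrm{E}_1(\mathrm{E}_2( \cdots (\mathrm{E}_r)))$, where each
$\mathrm{E}_j$ is $\ell_{q_j}$ or $S_{q_j}$. The following are
equivalent.
\begin{itemize}
\item[i)] $\Y$ embeds completely isomorphically into a noncommutative
$L_p$ space.
\item[ii)] $\Y$ embeds isomorphically into a noncommutative $L_p$
space.
\item[iii)] $p \le q_1 \le q_2 \le \cdots \le q_r \le 2$.
\end{itemize}
\end{theoC}

For instance, no von Neumann algebra predual contains an isomorphic
copy of $\ell_2(\ell_1)$, or of $\ell_q(\ell_r)$ with $r<q$.

The paper is organized as follows. Section \ref{S1} contains the
duality criterion. In Section \ref{S2} we estimate the random sums
and prove Theorem A, for which no change of density is required.
Theorem B is proved in Section \ref{S3}. The main result and its
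applications occupy Section \ref{S4}.

We end with the role of the $\mathrm{QWEP}$. In classical $L_p$
theory every subspace of $L_q$ is finitely representable in $\ell_p$.
When \cite{JP} was written no algebra failing the $\mathrm{QWEP}$ was
known, but such algebras exist by \cite{MIP} and \cite{Ki}. One might
hope that lowering the exponent and allowing a distortion always
brings $L_q(\M)$ back within reach of matrices. This is not so.

\begin{theoD}
Let $1 \le p < q < 2$. Let $\M$ be a von Neumann algebra with a
normal faithful tracial state and let $\M_\infty$ be its infinite
tensor power. Then $L_q(\M_\infty)$ embeds isomorphically into the
$L_p$ space of a $\mathrm{QWEP}$ algebra if and only if $\M$ is
$\mathrm{QWEP}$. In particular, there is a $\mathrm{II}_1$ factor
whose $L_q$ space is not crudely finitely representable in $S_p$ for
any $1 \le p < q < 2$.
\end{theoD}

We prove this only for infinite tensor powers. Moreover, our
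embeddings into $L_q$ are obtained from an ultraproduct, so that we
have no converse to the preservation of hyperfiniteness in \cite{JP}.

\subsection*{Background and notation}

We refer to \cite{PX} for noncommutative $L_p$ spaces. They carry the
natural operator space structure, for which $S_p^k(L_p(\A)) =
L_p(\Mat_k \ten \A)$. We write $L_r(\Mat_k;\X)$ for Pisier's space
$S_r^k(\X)$ with the trace normalized, and $(\delta_i)$ for the unit
vector basis of $\ell_q$. The following facts are found in the first
two chapters of \cite{P2}.
\begin{itemize}
\item[\textbf{(V1)}] The norm of $x$ in $L_r(\Mat_k;\X)$ is the
infimum of $\|\alpha\|_{2r} \|v\|_{\Mat_k(\X)} \|\beta\|_{2r}$ over
all factorizations $x = \alpha v \beta$. In particular, it increases
with $r$.
\item[\textbf{(V2)}] The spaces $L_r(\Mat_k; \ell_u^n(\X))$ form a
complex interpolation scale in $(1/r,1/u)$, isometrically.
\item[\textbf{(V3)}] For any fixed $r$, the cb-norm of $u: \X \to \Y$
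is the supremum over $k$ of the norms of $id \ten u: L_r(\Mat_k;\X)
\to L_r(\Mat_k;\Y)$. Complete isometries induce isometries.
\item[\textbf{(V4)}] We have $L_r(\Mat_k; \ell_r^n(\X)) =
\ell_r^n(L_r(\Mat_k;\X))$. The $r$-th power of the norm of $S_r(\X)$
is additive on block diagonal matrices.
\end{itemize}
The class of $\mathrm{QWEP}$ algebras is stable under direct sums,
corners, tensor products, increasing unions, crossed products by
amenable groups and passage to expected subalgebras, see
\cite{Ki,Oz}. By \cite{Ra}, an ultraproduct of spaces $L_q(\M_i)$ is
the $L_q$ space of the algebra $(\prod_{\mathcal{U}} \M_{i*})^*$.
This identification is compatible with matrix amplifications, and the
algebra is $\mathrm{QWEP}$ if all the $\M_i$ are, see \cite{J5}.

We treat the four forms of the main result together. An
\emph{admissible algebra} is an arbitrary von Neumann algebra or,
when proving (a), a $\mathrm{QWEP}$ one. An \emph{admissible matrix}
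is an arbitrary element of $\Mat_k \ten \X$ or, when proving (b), a
diagonal one. In the latter case we give $\X$ any operator space
structure, which does not affect the norms of diagonal matrices. By
(V3), an embedding $T: \Y \to L_r(\A)$ of distortion at most $D$ is,
after scaling, a linear map such that
\begin{equation} \label{dist}
\|w\|_{L_r(\Mat_k;\Y)} \le \|(id \ten T) w\|_r \le D \,
\|w\|_{L_r(\Mat_k;\Y)}
\end{equation}
for all admissible matrices $w$. The symbols $\lesssim$ and $\sim$
refer to constants which depend only on $p$ and $q$.

\numberwithin{equation}{section}

\section{On domination of matrices} \label{S1}

Given $x,y \in \Mat_k \ten \X$, we write $x \prec y$ if
$$\|(id \ten u) x\|_{L_q(\Mat_k \ten \M)} \le \|(id \ten u)
y\|_{L_q(\Mat_k \ten \M)}$$
for every admissible algebra $\M$ and every linear map $u: \X \to
L_q(\M)$. No continuity is required, and $u$ only needs to be defined
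on the span of the entries of $x$ and $y$. The following is a matrix
form of the criterion of Lindenstrauss and Pe{\l}czy\'nski \cite{LP}
for subspaces of $L_q$.

\begin{lemma} \label{criterion}
Let $D \ge 1$. The space $\X$ embeds with distortion at most $D$ into
the $L_q$ space of an admissible algebra if and only if, for all
admissible matrices,
$$x \prec y \quad \Longrightarrow \quad \|x\|_{L_q(\Mat_k;\X)} \le D
\, \|y\|_{L_q(\Mat_k;\X)}.$$
\end{lemma}

\dem Necessity follows from \eqref{dist}. For sufficiency we use
unnormalized traces, so that matrices can be enlarged by zeros, and
we write $\|x\|$ for the norm in $S_q(\X)$. Fix a finite set
$\mathsf{F}$ of admissible matrices. In $\R^{\mathsf{F}}$ consider
$$\Gamma = \Big\{ \big( \|(id \ten u)x\|_q^q \big)_{x \in \mathsf{F}}
\Big\} \quad \mbox{and} \quad \mathsf{B} = \prod_{x \in \mathsf{F}}
\big[ \|x\|^q, D^q \|x\|^q \big],$$
where $u$ runs over the linear maps into admissible $L_q$ spaces.
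Taking multiples and direct sums of maps, we see that $\Gamma$ is a
convex cone.

We claim that its closure meets $\mathsf{B}$. Otherwise there exists
$\lambda \in \R^{\mathsf{F}}$ which is nonpositive on $\Gamma$ and
strictly positive on $\mathsf{B}$. Form the block diagonal matrices
$$x_+ = \bigoplus_{\lambda_x > 0} \lambda_x^{1/q} x \quad \mbox{and}
\quad x_- = \bigoplus_{\lambda_x < 0} |\lambda_x|^{1/q} x.$$
The first property of $\lambda$ says that $x_+ \prec x_-$. Evaluating
$\lambda$ at the vertex of $\mathsf{B}$ where it is smallest, we get
$\|x_+\|^q - D^q \|x_-\|^q > 0$ from (V4). This contradicts the
hypothesis.

Hence, for each pair $i = (\mathsf{F},\varepsilon)$ there is a linear
map $u_i: \X \to L_q(\M_i)$, with $\M_i$ admissible, such that
$$\|x\|^q - \varepsilon \le \|(id \ten u_i) x\|_q^q \le D^q \|x\|^q +
\varepsilon \qquad (x \in \mathsf{F}).$$
Order these pairs by increasing $\mathsf{F}$ and decreasing
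$\varepsilon$, and take an ultrafilter which refines the order
filter. For each $v \in \X$ the family $(u_i(v))$ is eventually
bounded, so it defines an element of the ultraproduct. The resulting
linear map has distortion at most $D$. \fin

\section{The Hilbertian case} \label{S2}

The estimates in the first paragraph are valid for all $1 \le p < q
\le 2$ and will be used again in Section \ref{S4}. In the second
paragraph we apply them with $q=2$.

\subsection{Independent copies in $\ell_q(\X)$}

Let $\pi_j$ denote the embedding of an algebra as the $j$-th factor
of its $n$-fold tensor power. We use the same symbol after tensoring
with the identity of a space of coefficients. From now on $\|x\|$
stands for the norm of $x$ in $L_q(\Mat_k;\X)$.

\begin{lemma} \label{moments}
For each $x \in \Mat_k \ten \X$ there is a constant $\kappa(x)$ with
the following property. If $n \ge 1$, $a \in \C^n$ and $W = \sum_j
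a_j \pi_j(x) \ten \delta_j$, then
\begin{eqnarray*}
\|W\|_{L_q(\Mat_k^{\ten n}; \ell_q^n(\X))} & = & \|a\|_q \|x\|, \\
\|W\|_{L_{2q}(\Mat_k^{\ten n}; \ell_q^n(\X))}^{2q} & \le & (2
\|x\|)^{2q} \big( \|a\|_q^{2q} + \kappa(x) \|a\|_{2q}^{2q} \big).
\end{eqnarray*}
\end{lemma}

\dem The identity follows from (V4). By (V1) and polar decomposition,
write $x = \alpha v \beta$ with $\alpha, \beta \ge 0$,
$\|\alpha\|_{2q} = \|\beta\|_{2q} = 1$ and $\|v\|_{\Mat_k(\X)} \le 2
\|x\|$. Put $\alpha_j = |a_j|^{1/2} \pi_j(\alpha)$, $\beta_j =
|a_j|^{1/2} \pi_j(\beta)$ and $v_j = \mathrm{sgn}(a_j) \pi_j(v)$. On
the strip $0 \le \mathrm{Re} \, \zeta \le 1$ consider
$$F(\zeta) = \sum_{j=1}^n \alpha_j^{q \zeta} v_j \beta_j^{q \zeta}
\ten \delta_j,$$
where the powers are taken on the supports. We have $F(1/q) = W$. If
$\mathrm{Re} \, \zeta = 0$, the norm of $F(\zeta)$ in
$L_\infty(\ell_\infty^n(\X))$ is at most $2\|x\|$.

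Let $A = \sum_j \alpha_j^{2q}$ and $B = \sum_j \beta_j^{2q}$. If
$\mathrm{Re} \, \zeta = 1$, then
$$F(\zeta) = A^{\frac12} \, \omega \, \mathrm{diag}(v_j \ten
\delta_j) \, \omega' B^{\frac12}$$
for a contractive row $\omega$ and a contractive column $\omega'$
with entries in $\Mat_k^{\ten n}$. By Ruan's axioms and (V1), the
norm of $F(\zeta)$ in $L_2(\ell_1^n(\X))$ is at most $2 \|x\|
(\|A\|_2 \|B\|_2)^{1/2}$. Now (V2) gives
$$\|W\|_{L_{2q}(\ell_q^n(\X))}^{2q} \le (2\|x\|)^{2q} \|A\|_2
\|B\|_2.$$
Finally, $A = \sum_j |a_j|^q \pi_j(\alpha^{2q})$ and $\alpha^{2q}$
has trace $1$. By independence
$$\|A\|_2^2 \le \|a\|_q^{2q} + \|\alpha\|_{4q}^{4q}
\|a\|_{2q}^{2q},$$
and similarly for $B$. Take $\kappa(x) = \max \{
\|\alpha\|_{4q}^{4q}, \|\beta\|_{4q}^{4q} \}$. \fin

To cover $p=1$ we shall need identically distributed variables, so we
choose the coordinates of $\ell_q$ at random. Given integers $n$ and
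$m$, let $\varepsilon_j, t_j, i_j$ $(1 \le j \le n)$ be independent
and uniformly distributed on $\{\pm 1\}$, on $(0,n)$ and on $\{1,
\ldots, m\}$ respectively. For a bounded measurable function $\xi$
supported in $(0,n)$ we set
$$\Sigma(\xi,x) = \sum_{j=1}^n \varepsilon_j \, \xi(t_j) \, \pi_j(x)
\ten \delta_{i_j} \in \Mat_k^{\ten n} \ten \ell_q^m(\X).$$
The norms of $\xi$ refer to Lebesgue measure. For a random element
$\Sigma$ of the latter space, we write
$$\tn{\Sigma}_r = \Big( \E \, \|\Sigma\|_{L_r(\Mat_k^{\ten n};
\ell_q^m(\X))}^r \Big)^{\frac1r}.$$

\begin{lemma} \label{lln}
There is an integer $\nu = \nu(p,q)$ such that, if $m = \nu n$ and
\begin{equation} \label{flat}
(1 + \kappa(x)) \, \|\xi\|_{2q}^{2q} \le \|\xi\|_q^{2q},
\end{equation}
then $\tn{\Sigma(\xi,x)}_p \sim \|\xi\|_q \|x\|$.
\end{lemma}

\dem We may assume that $\|\xi\|_q = \|x\| = 1$ and $\nu \ge 2$. Let
$N_j$ be the number of indices $l$ with $i_l = i_j$. Then $\E(N_j -
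1) \le 1/\nu$. Write $\Sigma(\xi,x) = \Sigma' + \Sigma''$, where
$\Sigma'$ collects the terms with $N_j=1$. By (V4), the triangle
inequality and H\"older's inequality in each coordinate,
\begin{equation} \label{collisions}
\tn{\Sigma''}_q^q \le \sum_{j=1}^n \E |\xi(t_j)|^q \, \E \big(
N_j^{q-1} 1_{N_j \ge 2} \big) \le \frac{2}{\nu}.
\end{equation}
Here we used $\sum_j \E |\xi(t_j)|^q = 1$ and $N^{q-1} \le 2(N-1)$
for $N \ge 2$.

The terms of $\Sigma'$ lie in distinct coordinates, so Lemma
\ref{moments} applies to each of its values. First,
$\tn{\Sigma'}_q^q = \mathbb{P}(N_1 = 1)$, and hence $\frac12 \le
\tn{\Sigma'}_q \le 1$. Second, since
$$\E \Big( \sum_{j=1}^n |\xi(t_j)|^q \Big)^2 \le 1 +
\|\xi\|_{2q}^{2q} \quad \mbox{and} \quad \E \sum_{j=1}^n
|\xi(t_j)|^{2q} = \|\xi\|_{2q}^{2q},$$
condition \eqref{flat} gives $\tn{\Sigma'}_{2q} \le 4$. Define $0 <
\theta < 1$ by $1/q = (1-\theta)/p + \theta/(2q)$. By (V2) and
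H\"older's inequality,
$$\tfrac12 \le \tn{\Sigma'}_q \le \tn{\Sigma'}_p^{1-\theta} \,
4^\theta.$$
Therefore $c \le \tn{\Sigma'}_p \le 1$ for some $c = c(p,q) > 0$
independent of $\nu$. By \eqref{collisions}, it suffices to take
$\nu$ such that $(2/\nu)^{1/q} \le c/2$. \fin

We keep this value of $\nu$ in what follows. Next we recall the
noncommutative Rosenthal inequality. The second and third terms in
\eqref{defK} define the conditional row and column norms of $L_p$
relative to $\NN$, see \cite[Section 3]{JP}. In particular $\K$
satisfies the triangle inequality. It is clear that $\K$ does not
increase when $z$ is multiplied by the indicator of a subset of
$\R_+$.

\begin{lemma}[\cite{J3,JX}] \label{rosenthal}
Let $1 \le p < 2$ and let $z \in L_p(\R_+; L_p(\PP \ten \NN))$ be
supported in $(0,n)$. Then, with constants depending only on $p$,
$$\Big( \E \, \Big\| \sum_{j=1}^n \varepsilon_j \pi_j(z(t_j))
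\Big\|_{L_p(\PP^{\ten n} \ten \NN)}^p \Big)^{\frac1p} \sim \K(z).$$
\end{lemma}

For $p=1$ this is Junge's inequality \cite{J3} for independent copies
over $\NN$, which is also stated in \cite[Section 4.2]{JP}. For $1 <
p < 2$ it is the Junge/Xu inequality \cite[Theorem 3.2]{JX}. The
latter allows a different decomposition for each summand, but we may
take the conditional expectation of the $j$-th decomposition onto the
$j$-th copy and then average over $j$. The usual factors $n^{1/p}$
and $n^{1/2}$ are absorbed by the Lebesgue measure of $(0,n)$.

\begin{proposition} \label{test}
Assume that $\ell_q(\X)$ embeds with distortion at most $D$ into the
$L_p$ space of an admissible algebra. Let $\mathrm{F} \subset \X$ be
finite dimensional, $n \ge 1$ and $m = \nu n$. Then there exist an
admissible algebra $\NN$ with a normal faithful tracial state and a
linear map $T: \ell_q^m(\mathrm{F}) \to \NN \subset L_p(\NN)$ which
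satisfies \eqref{dist} with $2D$ in place of $D$. For $x \in \Mat_k
\ten \mathrm{F}$ put
$$Z_x = \sum_{i=1}^m \delta_i \ten (id \ten T)(x \ten \delta_i) \in
\PP \ten \NN, \qquad \PP = \ell_\infty^m \ten \Mat_k,$$
where $\PP$ has the product of the uniform measure and the normalized
trace. If $x$ is admissible and $\xi$ is bounded, supported in
$(0,n)$ and satisfies \eqref{flat}, then
\begin{equation} \label{twosided}
\|\xi\|_q \|x\| \lesssim \K(\xi \ten Z_x) \lesssim D \, \|\xi\|_q
\|x\|.
\end{equation}
\end{proposition}

\dem The image of $\ell_q^m(\mathrm{F})$ is supported in a
$\sigma$-finite corner $\A$ of the given algebra. We apply Haagerup's
reduction theorem \cite{HJX}. It says that $\A$ is an expected
subalgebra of a crossed product $\mathcal{R}$ of $\A$ by the dyadic
rationals, and that $\mathcal{R}$ has an increasing sequence of
finite expected subalgebras whose $L_p$ spaces have dense union in
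$L_p(\mathcal{R})$. These subalgebras are admissible, and the
inclusions of $L_p$ spaces are completely isometric. In a tracial
$L_p$ space bounded elements are dense. As $\ell_q^m(\mathrm{F})$ is
finite dimensional, a small perturbation of the images of a basis is
small in cb-norm. After rescaling, this produces $\NN$ and $T$.

If we regard $\ell_\infty^m$ as the algebra of the random index
$i_j$, we have
$$(id \ten T) \, \Sigma(\xi,x) = \sum_{j=1}^n \varepsilon_j \pi_j
\big( \xi(t_j) Z_x \big).$$
The values of $\Sigma(\xi,x)$ are admissible matrices. Thus
\eqref{twosided} follows from Lemmas \ref{lln} and \ref{rosenthal}.
\fin

\subsection{Embeddings of $\ell_2(\X)$}

For $q=2$, a relation $x \prec y$ is implemented by a map on the
whole matrix algebra. This map may have a large norm on $L_p$, which
we compensate by a dilation of $\R_+$.

\begin{proposition} \label{hilbert}
Let $1 \le p < q = 2$. If $\ell_2(\X)$ embeds with distortion at most
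$D$ into the $L_p$ space of an admissible algebra, then $x \prec y$
implies $\|x\| \lesssim D \|y\|$ for all admissible $x,y \in \Mat_k
\ten \X$.
\end{proposition}

\dem Testing $x \prec y$ on linear functionals $\varphi$, we see that
$$\Psi: (id \ten \varphi) y \mapsto (id \ten \varphi) x$$
is a well defined contraction on a subspace of $L_2(\Mat_k)$. Extend
it by zero on the orthogonal complement. Then $(\Psi \ten id) y = x$.
Since $\Psi$ is a finite sum of two-sided multiplications, there is a
constant $\gamma$ which bounds the norm of $\Psi \ten id$ on
$L_p(\Mat_k \ten \M)$ for every $\M$. Fix $0 < \eta < 1$ with $\gamma
\eta^{1/p - 1/2} \le 1$.

Apply Proposition \ref{test} to the span $\mathrm{F}$ of the entries
of $x$ and $y$. Let $\Psi$ act on the factor $\Mat_k$ of $\PP \ten
\NN$, so that $\Psi(Z_y) = Z_x$, and define
$$(Vz)(t) = \eta^{-\frac12} \, \Psi \big( z(t/\eta) \big).$$
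This is an $\NN$-bimodule map which is contractive on $L_2$ and, by
the choice of $\eta$, on $L_p$. Therefore $\K(Vz) \le \K(z)$. With
$\xi_\lambda = \lambda^{-1/2} 1_{(0,\lambda)}$ we have $V(\xi_n \ten
Z_y) = \xi_{\eta n} \ten Z_x$. Moreover $\|\xi_\lambda\|_2 = 1$ and
$\|\xi_\lambda\|_4^4 = 1/\lambda$. Since $\eta$ does not depend on
$n$, both pairs $(\xi_{\eta n},x)$ and $(\xi_n,y)$ satisfy
\eqref{flat} for $n$ large. Then \eqref{twosided} gives
$$\|x\| \lesssim \K(\xi_{\eta n} \ten Z_x) \le \K(\xi_n \ten Z_y)
\lesssim D \|y\|,$$
as required. \fin

\demof{Theorem A} By Proposition \ref{hilbert} and Lemma
\ref{criterion}, the hypothesis implies that $\X$ embeds into some
$L_2(\M)$. This is an operator Hilbert space, and so are its closed
subspaces \cite{P1}. Conversely, $\ell_2(\mathrm{OH}(I))$ is an $L_2$
space, and it embeds into an $L_p$ space by \cite{JP}. \fin

\section{A change of density for stable tails} \label{S3}

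In this section $1 \le p < q < 2$ and we prove Theorem B. Given a
dyadic density $e$, we write
$$\Phi_e(Z) = \Big( \sum_{j \ge 0} 2^{j(1-\frac qp)} \|h_j(Z)\|_q^q
\Big)^{\frac1q}.$$
Elements of $\NN$ act on the last tensor factor. Note that the maps
$h_j$ are mutually orthogonal projections on $L_2$, and that $1 - 2/p
= -2/s$.

\subsection{Finding the density}

Assume that $\K(t^{-1/q} \ten Z) < 1$. We shall find $e$ such that
$\Phi_e(Z)^q \le 20 \cdot 3^q$. Choose a decomposition
$$t^{-\frac1q} Z = a(t) + r b(t) + c(t) r'$$
with $\|a\|_p \le 1$, with $\|r\|_s, \|r'\|_s \le 1/\sqrt2$ and with
$\|b\|_2, \|c\|_2 \le \sqrt2$. Set $\rho = (rr^* + r'^*r')^{1/2}$.
Since $s \ge 2$, we have $\|\rho\|_s \le 1$. There are contractions
$v,v' \in \NN$ with $r = \rho v$ and $r' = v' \rho$. Absorbing them
into $b$ and $c$, we may assume that $r = r' = \rho$. Define
$$e_0 = 1_{[0,2)}(\rho^s) \quad \mbox{and} \quad e_j =
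1_{[2^j,2^{j+1})}(\rho^s) \quad (j \ge 1).$$
Then $\sum_j 2^j \tau(e_j) \le 1 + \tau(\rho^s) \le 2$, so that $e$
is a dyadic density.

Let $g = \rho b + c \rho$. The operator $\rho$ commutes with every
$f_j$, whence
$$h_j(g) = \rho f_j \, h_j(b) + h_j(c) \, f_j \rho, \qquad \|\rho
f_j\|_\infty \le \sqrt2 \; 2^{j/s}.$$
By orthogonality of the maps $h_j$ we obtain
\begin{equation} \label{L2part}
\sum_{j \ge 0} 2^{-2j/s} \|h_j(g)\|_2^2 \le 2 \big( \|b\|_2 + \|c\|_2
\big)^2 \le 16.
\end{equation}

For a measurable operator $z$ over $L_\infty(\R_+) \bar\ten \PP
\bar\ten \NN$, let $\lambda(z,\eta)$ be the trace of
$1_{(\eta,\infty)}(|z|)$. We recall from \cite{FK} that
$\lambda(z+z', \eta+\eta') \le \lambda(z,\eta) + \lambda(z',\eta')$,
and that multiplication by contractions does not increase $\lambda$.
Since $h_j(a)$ is the difference of two compressions of $a$, we have
$\lambda(h_j(a), 2\eta) \le 2 \lambda(a,\eta)$. On the other hand,
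integration in $t$ gives the identity
$$\lambda \big( t^{-\frac1q} \ten h_j(Z), \eta \big) = \eta^{-q}
\|h_j(Z)\|_q^q.$$
We use it with $\eta = 3 \cdot 2^{j/p}$. From $t^{-1/q} h_j(Z) =
h_j(a) + h_j(g)$ and Chebyshev's inequality we get
\begin{eqnarray*}
3^{-q} \, 2^{j(1-\frac qp)} \|h_j(Z)\|_q^q & \le & 2^j \lambda \big(
h_j(a), 2 \cdot 2^{j/p} \big) + 2^j \lambda \big( h_j(g), 2^{j/p}
\big) \\ & \le & 2 \cdot 2^j \lambda \big( a, 2^{j/p} \big) +
2^{-2j/s} \|h_j(g)\|_2^2.
\end{eqnarray*}
The scalar inequality $\sum_{j \ge 0} 2^j 1_{\{u > 2^j\}} \le 2u$,
applied to $|a|^p$, shows that
$$\sum_{j \ge 0} 2^j \lambda \big( a, 2^{j/p} \big) \le 2 \|a\|_p^p
\le 2.$$
Summing over $j$ and using \eqref{L2part}, we find $\Phi_e(Z)^q \le
20 \cdot 3^q$. By homogeneity, this proves one half of Theorem B.

\subsection{Finding the decomposition}

Now let $e$ be a dyadic density with $\Phi_e(Z) \le 1$. Put
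$$Z_j' = e_j Z f_j = e_j h_j(Z) \quad \mbox{and} \quad Z_j'' =
f_{j-1} Z e_j = f_{j-1} h_j(Z).$$
Both operators have $q$-norm at most $\|h_j(Z)\|_q$. The series $Z' =
\sum_j Z_j'$ and $Z'' = \sum_j Z_j''$ converge in $L_2$, and $Z = Z'
+ Z''$. We cut $t^{-1/q} Z_j'$ at height $2^{j/p}$, by setting
$$a_j(t) = t^{-\frac1q} Z_j' \, 1_{(2^{j/p},\infty)} \big(
t^{-\frac1q} |Z_j'| \big) \quad \mbox{and} \quad g_j(t) =
t^{-\frac1q} Z_j' - a_j(t).$$
As $p<q<2$, functional calculus and integration in $t$ yield
\begin{eqnarray*}
\|a_j\|_p^p & = & \frac{q}{q-p} \, 2^{j(1-\frac qp)} \|Z_j'\|_q^q, \\
2^{-2j/s} \|g_j\|_2^2 & = & \frac{q}{2-q} \, 2^{j(1-\frac qp)}
\|Z_j'\|_q^q.
\end{eqnarray*}
The left supports of $a_j$ and $g_j$ are dominated by $e_j$. Since
$p/2 \le 1$, it follows for finite sums that
$$\Big\| \sum_j a_j \Big\|_p^p = \Big\| \sum_j a_j^* a_j
\Big\|_{p/2}^{p/2} \le \sum_j \|a_j\|_p^p.$$
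Thus $a = \sum_j a_j$ converges in $L_p$ and $\|a\|_p \lesssim 1$.
The series $b = \sum_j 2^{-j/s} g_j$ is orthogonal and $\|b\|_2
\lesssim 1$. Finally, $r = \sum_j 2^{j/s} e_j$ satisfies $\|r\|_s^s
\le 2$. We have
$$t^{-\frac1q} Z' = a(t) + r b(t),$$
because both sides agree after multiplication on the left by each
$e_j$. This shows that $\K(t^{-1/q} \ten Z') \lesssim 1$. The
operators $Z_j''$ have right supports dominated by $e_j$, so the same
argument applied to their adjoints gives $\K(t^{-1/q} \ten Z'')
\lesssim 1$. Theorem B follows. \fin

\section{Recovering the embedding into $L_q$} \label{S4}

\subsection{The general case}

For $q<2$ we apply Proposition \ref{test} to the function $t^{-1/q}$
restricted to $(1,n)$. Its $q$-norm diverges logarithmically, as do
the truncated $q$-th moments of a stable variable, while the two
omitted intervals contribute a bounded amount.

\vskip5pt

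\demof{the main result} Assume i). Then $\ell_q(\X)$ embeds into
$L_q(\ell_\infty \bar\ten \M)$ with the same distortion, and ii)
follows from \cite{JP}. The distortion lost in this step can be
bounded in terms of $p$ and $q$. Otherwise the theorem of \cite{JP}
would fail for a direct sum of admissible algebras.

Assume now that ii) holds with distortion $D$. Let $x \prec y$ be
admissible elements of $\Mat_k \ten \X$. By Lemma \ref{criterion}, we
have to show that
\begin{equation} \label{goal}
\|x\| \lesssim D \, \|y\|.
\end{equation}
For $q=2$ this is Proposition \ref{hilbert}, so let $q<2$. Let
$\mathrm{F}$ be the span of the entries of $x$ and $y$. Given $n$,
take $m = \nu n$ and let $\NN$ and $T$ be as in Proposition
\ref{test}.

For a dyadic density $e$ in $\NN$, consider the linear maps
$$u_{ij}: v \in \mathrm{F} \mapsto h_j \big( T(v \ten \delta_i) \big)
\in L_q(\NN).$$
By the definition of $Z_x$,
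$$\Phi_e(Z_x)^q = \frac1m \sum_{i=1}^m \sum_{j \ge 0} 2^{j(1-\frac
qp)} \big\| (id \ten u_{ij}) x \big\|_q^q,$$
and likewise for $y$. Since $\NN$ is admissible and $x \prec y$, we
have $\Phi_e(Z_x) \le \Phi_e(Z_y)$ for every $e$. Theorem B then
gives
\begin{equation} \label{monotone}
\K \big( t^{-\frac1q} \ten Z_x \big) \lesssim \K \big( t^{-\frac1q}
\ten Z_y \big).
\end{equation}

Let $\xi_0$, $\xi$ and $\xi_\infty$ be the restrictions of $t^{-1/q}$
to $(0,1)$, $(1,n)$ and $(n,\infty)$. Since $\|\xi\|_q^q = \log n$
and $\|\xi\|_{2q} \le 1$, condition \eqref{flat} holds for both $x$
and $y$ when $n$ is large. Hence
\begin{equation} \label{window}
\begin{array}{rcl}
(\log n)^{\frac1q} \|x\| & \lesssim & \K(\xi \ten Z_x) \ \le \ \K
\big( t^{-\frac1q} \ten Z_x \big), \\ [5pt] \K(\xi \ten Z_y) &
\lesssim & D \, (\log n)^{\frac1q} \|y\|.
\end{array}
\end{equation}
For the first omitted interval we use the $L_p$ term of $\K$. As
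$p<q$,
\begin{equation} \label{tail0}
\K(\xi_0 \ten Z_y) \le \|\xi_0\|_p \|Z_y\|_p \lesssim D \, \|y\|.
\end{equation}

For the second one we use the noncommutative Khintchine inequality
\cite{LuP}. In factorized form, it says that any $z_1, \ldots, z_m
\in L_p(\NN)$ can be written as $z_i = r b_i + c_i r'$ with
$$\|r\|_s \Big( \sum_{i=1}^m \|b_i\|_2^2 \Big)^{\frac12} + \Big(
\sum_{i=1}^m \|c_i\|_2^2 \Big)^{\frac12} \|r'\|_s \lesssim \E \,
\Big\| \sum_{i=1}^m \varepsilon_i z_i \Big\|_p.$$
We apply it to $z_i = T(y_{\alpha\beta} \ten \delta_i)$, separately
for each entry $y_{\alpha\beta}$ of $y$. The right hand side is at
most $2D m^{1/q} \|y_{\alpha\beta}\|_\X$. The normalization of the
measure on $\{1, \ldots, m\}$ contributes a factor $m^{-1/2}$ to the
$L_2$ norms, and $\|\xi_\infty\|_2 \sim n^{1/2 - 1/q}$. Since $m =
\nu n$, we obtain
\begin{equation} \label{tailinfty}
\K(\xi_\infty \ten Z_y) \lesssim D \, n^{\frac12 - \frac1q}
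m^{\frac1q - \frac12} \sum_{\alpha,\beta} \|y_{\alpha\beta}\|_\X
\lesssim D \sum_{\alpha,\beta} \|y_{\alpha\beta}\|_\X.
\end{equation}
Combining \eqref{monotone}, \eqref{window}, \eqref{tail0} and
\eqref{tailinfty}, we arrive at
$$(\log n)^{\frac1q} \|x\| \lesssim D \Big( (\log n)^{\frac1q} \|y\|
+ \|y\| + \sum_{\alpha,\beta} \|y_{\alpha\beta}\|_\X \Big).$$
Neither $\NN$ nor $T$ appears in this inequality. Dividing by $(\log
n)^{1/q}$ and letting $n \to \infty$ we get \eqref{goal}. \fin

\subsection{Iterated Schatten classes}

Here the main result is used to remove one layer at a time.

\vskip5pt

\demof{Theorem C} We use induction on $r$, for all $p$ at once. Write
$\Y = \mathrm{E}_1(\Y')$, with $\Y' = \C$ if $r=1$. The implication
i) $\Rightarrow$ ii) is trivial.

Assume ii). The space $\Y$ contains $\ell_{q_1}(\Y')$ isometrically,
and in particular it contains $\ell_{q_1}$. Noncommutative $L_p$ has
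type $p$ and cotype $2$, see \cite{PX}, so that $p \le q_1 \le 2$.
Moreover, $\Y'$ embeds isomorphically into a noncommutative $L_{q_1}$
space. This is obvious if $q_1 = p$, and it is part (b) of the main
result if $q_1 > p$. The induction hypothesis now gives iii).

Assume iii). By induction, $\Y'$ embeds completely isomorphically
into some $L_{q_1}(\M)$. Hence $\Y$ embeds completely isomorphically
into $L_{q_1}(\mathcal{B}(\ell_2) \bar\ten \M)$. If $q_1 > p$, we
conclude by \cite{JP}. \fin

\subsection{Algebras without the QWEP}

Domination is preserved by tensor products. This allows us to remove
the constant in the main result by the usual tensor power argument.

\vskip5pt

\demof{Theorem D} If $\M$ is $\mathrm{QWEP}$, so is $\M_\infty$, and
the embedding is given by \cite{JP}. For the converse we may assume
that $\M \neq \C$. We work with $\mathrm{QWEP}$ algebras and diagonal
matrices, which we view as finite families of vectors.

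The algebra generated by the factors of $\M_\infty$ beyond the first
$n$ contains an infinite sequence of nonzero orthogonal projections.
Thus $L_q(\M_\infty)$ contains $\ell_q(L_q(\M^{\ten n}))$
isometrically. By the main result there is a constant $D$,
independent of $n$, such that $L_q(\M^{\ten n})$ embeds with
distortion at most $D$ into the $L_q$ space of a $\mathrm{QWEP}$
algebra.

Let $(x_i) \prec (y_j)$ be finite families in $L_q(\M)$. If $(w_l)$
is a finite family in another $L_q$ space and $u$ is a linear map on
the tensor product, we may apply the relation to each map $u( \,
\cdot \ten w_l)$ and add. This shows that $(x_i \ten w_l) \prec (y_j
\ten w_l)$. Changing one tensor factor at a time, we deduce
$$(x_{i_1} \ten \cdots \ten x_{i_n}) \prec (y_{j_1} \ten \cdots \ten
y_{j_n}) \quad \mbox{in} \quad L_q(\M^{\ten n}).$$
By Lemma \ref{criterion},
$$\Big( \sum_i \|x_i\|_q^q \Big)^n \le D^q \Big( \sum_j \|y_j\|_q^q
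\Big)^n$$
for every $n$. Therefore $\sum_i \|x_i\|_q^q \le \sum_j \|y_j\|_q^q$.
A second use of Lemma \ref{criterion} provides a linear
\emph{isometry} $u: L_q(\M) \to L_q(\A)$ with $\A$ a $\mathrm{QWEP}$
algebra.

Let $\tau$ be the trace of $\M$. We use Yeadon's theorem \cite{Ye},
in the form valid for arbitrary target algebras \cite[Theorem
3.1]{JRS}. For $1 \le r < \infty$ with $r \neq 2$, the isometries
$L_r(\M) \to L_r(\A)$ are exactly the maps $x \mapsto w
\varphi^{1/r} J(x)$. Here $J: \M \to \A$ is a normal Jordan
monomorphism, $w$ is a partial isometry with $w^*w = J(1)$, and
$\varphi$ is a normal positive functional with support $J(1)$, whose
centralizer contains $J(\M)$ and which satisfies $\varphi \circ J =
\tau$. These conditions do not involve $r$. Hence the triple
$(w,\varphi,J)$ associated to $u$ also defines an isometry $L_1(\M)
\to L_1(\A)$. By Kirchberg's theorem \cite{Ki}, see also \cite{Oz}, a
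von Neumann algebra is $\mathrm{QWEP}$ if and only if its predual is
finitely representable in $S_1$. It follows that $\M$ is
$\mathrm{QWEP}$.

For the last assertion, \cite{MIP} provides a $\mathrm{II}_1$ factor
$\M$ with separable predual which is not Connes embeddable, and hence
not $\mathrm{QWEP}$ by \cite{Ki}. Then $\M_\infty$ is a
$\mathrm{II}_1$ factor. If $L_q(\M_\infty)$ were crudely finitely
representable in $S_p$, it would embed isomorphically into an
ultrapower of $S_p$. That is the $L_p$ space of a $\mathrm{QWEP}$
algebra, in contradiction with the first part. \fin

\end{document}
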